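\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathfrak{H}}
\newcommand{\Kk}{\mathfrak{K}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\tr}{\mathrm{trace}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\textbf{\Large THE LANDAU COLLISION OPERATOR AND THE COULOMB LOGARITHM FROM THE MAGNETIC VON NEUMANN EQUATION}}
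\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Landau's collision operator is obtained from the von Neumann equation of $N$ point charges in a non-constant magnetic field in three dimensions. The interaction is the exact Coulomb potential, without cutoff, screening or noise. For $\hbar=N^{-s}$ with $0<s<\frac12$, the first marginal differs from the Hartree solution, to leading order, by $N^{-1}\log(1/\hbar)$ times the solution of the linearized Vlasov--Poisson equation whose source is the Landau operator. This holds on a time interval independent of $N$, and more generally as long as the Vlasov--Poisson solution is smooth and almost no pair of its characteristics meets twice. As applications, the Landau operator is shown to give the leading order evolution of the spectrum of the first marginal, and the rate $1/N$ in the Coulomb mean field limit is shown not to be uniform in $\hbar$.
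\end{abstract}

\section{Introduction}

We extract Landau's collision operator, together with the logarithm in front of it, from the reversible dynamics of $N$ quantum point charges. Set $\Hh:=L^2(\R^3)$ and
\[
\Pi:=-i\hbar\nabla+A(x),\qquad H_0:=\tfrac12|\Pi|^2+V_{\rm ext}(x),\qquad V(x):=\pm\frac1{|x|}.
\]
The $N$-body von Neumann equation with magnetic vector potential $A$, external potential $V_{\rm ext}$ and factorized initial data is
\begin{equation}\label{vN}
\partial_tR_N+\frac i\hbar[\mathscr H_N,R_N]=0,\qquad R_N|_{t=0}=(R^{\ini})^{\otimes N},
\end{equation}
where $R^{\ini}$ is a density operator on $\Hh$ and
\[
\mathscr H_N:=\sum_{j=1}^N(H_0)_j+\frac1{N-1}\sum_{i<j}V(x_i-x_j).
\]
We write $R_{N:j}$ for the $j$-th marginal of $R_N$. For large $N$ one compares $R_{N:1}$ with the solution of the Hartree equation
\begin{equation}\label{Hartree}
\partial_tR_\hbar+\frac i\hbar[H_0+V\star\rho_{R_\hbar},R_\hbar]=0,\qquad R_\hbar|_{t=0}=R^{\ini},
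\end{equation}
where $\rho_R(x):=R(x,x)$. Its classical limit is the magnetic Vlasov--Poisson equation
\begin{equation}\label{VP}
\partial_tf+\{h_f,f\}=0,\qquad h_f:=\tfrac12|\xi+A(x)|^2+V_{\rm ext}+V\star\rho_f .
\end{equation}
Here $\rho_f:=\int f\,d\xi$ and $\{a,b\}:=\nabla_\xi a\cdot\nabla_xb-\nabla_xa\cdot\nabla_\xi b$.

Neither (\ref{Hartree}) nor (\ref{VP}) accounts for collisions. According to Landau \cite{Landau}, their effect is to add a term $\nu\Qq(f)$ to the right hand side of (\ref{VP}), where
\begin{equation}\label{LandauOp}
\Qq(f):=\nabla_\xi\cdot\int_{\R^3}\mathsf B(\xi-\xi_*)\,(\nabla_\xi-\nabla_{\xi_*})\big(f(x,\xi)f(x,\xi_*)\big)\,d\xi_*,
\qquad \mathsf B(v):=\frac{2\pi}{|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big).
\end{equation}
The collision frequency $\nu$ is $1/N$ times a logarithmically divergent integral over impact parameters, which is cut off by hand. The upper cutoff is the Debye length, which is of order $1$ in our units. The lower one is the larger of the de Broglie wavelength $\hbar$ and the distance of closest approach $1/N$. For $\hbar\gg1/N$ the prediction is therefore
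\[
\nu=\frac{\Lambda}{N},\qquad \Lambda:=\log\frac1\hbar .
\]
We prove that this is the leading correction to the mean field limit of (\ref{vN}), including the constant $2\pi$. Both cutoffs are produced by the dynamics.

\medskip
The mean field and classical limits have been studied extensively. For $C^{1,1}$ interactions, Golse, Mouhot and Paul \cite{GMP} and Golse and Paul \cite{GP} obtained estimates which remain meaningful as $\hbar\to0$; see also \cite{GPP}. The method of \cite{GP} was extended to magnetic fields by Ben Porat \cite{BP}, whose paper is our starting point. It raises the question of how the mean field limit with Coulomb interaction behaves as $\hbar\to0$, with or without a magnetic field. For fixed $\hbar$ this limit is due to L\"uhrmann \cite{Lu} in the magnetic case, and for pure states with $A=0$ it holds at the rate $1/N$ \cite{CLS}. The limit from (\ref{Hartree}) to (\ref{VP}) is treated in \cite{LP,LS,CLSa} and, with a magnetic field, in \cite{CY}. Joint limits are known for Coulomb forces and monokinetic data \cite{GPc,BP2}, and for fermions with milder interactions \cite{CLSb,CS}. For classical particles, the recent works \cite{DJ,NN} reach the Coulomb force in two dimensions and, with vanishing noise, all weaker singularities in three. They stop short of the 3D Coulomb force, which fails logarithmically to belong to $H^{-1/2}_{\rm loc}$.

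Much less is known about the collisional correction. Corrections of order $1/N$ have been analyzed for fixed $\hbar$ in \cite{PPS,BPPS}. For classical particles with a smooth potential, Duerinckx \cite{D} and Duerinckx and Saint-Raymond \cite{DSR} justified the correction of order $1/N$ and related it to the Lenard--Balescu operator. A consistency result for the Landau equation in the weak coupling limit, again for smooth potentials, is due to Bobylev, Pulvirenti and Saffirio \cite{BPS}. No Coulomb logarithm occurs in these settings. The Landau equation has also been derived from other kinetic models: from a truncated hierarchy in \cite{VW}, and from the classical or quantum Boltzmann equation in \cite{AV,HLP}. We know of no earlier proof that the term $\Lambda N^{-1}\Qq(f)$ arises from a Hamiltonian system of Coulomb particles.

\medskip
Let us outline the argument. A square root of $R_N$ is a bosonic wave function over the space of Hilbert--Schmidt operators, and initially it is a pure condensate. Such purifications were used for mixed states in \cite{AS,BJPSS,CLSb}. The fluctuations around the condensate are described by Bogoliubov theory, which we use in the form given in \cite{LNS,NaNa}. The difficulty is that the source of pair excitations has norm of order $\hbar^{-1/2}$, because $\nabla V\notin L^2_{\rm loc}$. Its time integral is much smaller. The reason is the identity
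\begin{equation}\label{auto}
\int_{\R^3}\nabla V(y+\tau v)\otimes\nabla V(y)\,dy=\frac{\mathsf B(v)}{\tau},
\end{equation}
which expresses the $1/\tau$ decay of force correlations found by Chandrasekhar \cite{Ch}. Our main estimate is a quantum version of (\ref{auto}) along the magnetic Hartree flow, valid for $\hbar\ll\tau\ll1$. Integration in $\tau$ then produces both $\Lambda$ and $\mathsf B$.

Since the effect we are after has size $\Lambda/N$, a norm approximation of the wave function is not accurate enough to detect it. We show that the probability of finding $n$ quasi-particles on top of the Bogoliubov state decays like a power of $N$ proportional to $n$. We then test the dynamics against an observable which has already been integrated in time.

\medskip
Section \ref{s2} contains the assumptions and the main results. Section \ref{s3} collects bounds on the Hartree solution and its linearization. The quantum version of (\ref{auto}) is proved in Section \ref{s4} and the $N$-body estimates in Section \ref{s5}. They are combined in Section \ref{s6}, and Section \ref{s7} contains the applications. Finally, Section \ref{s8} defines the dynamics and removes an auxiliary regularization.

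\section{Preliminaries and Main Results}\label{s2}

We denote by $\Op$ the semi-classical Weyl quantization, by $\|\cdot\|_r$ the Schatten norms and by $C_b^\infty$ the space of smooth functions which are bounded together with all their derivatives. Our assumptions are the following.

\smallskip
$(\mathbb A)$ $A$ and $V_{\rm ext}\ge0$ are smooth. The derivatives of $A$ of order $\ge1$ and those of $V_{\rm ext}$ of order $\ge2$ are bounded.

$(\mathbb D)$ $R^{\ini}=(2\pi\hbar)^3\Op(g^{\ini})^2$, where $g^{\ini}\in C_c^\infty(\R^6)$ is real and $\|g^{\ini}\|_{L^2}=1$. Equation (\ref{VP}) has a smooth compactly supported solution $f$ on $[0,T]$ with $f(0)=(g^{\ini})^2$.

$(\mathbb S)$ For some $\delta>0$ one has $N^{-\frac12+\delta}\le\hbar\le N^{-\delta}$.

\smallskip
Let $Z_{t,s}$ be the Hamiltonian flow of $h_f$ from time $s$ to time $t$, and let $\mathcal K_t:=\mathrm{supp}\,f(t)$. Let $f^{\rm L}$ be the solution of
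\begin{equation}\label{lin}
\partial_tf^{\rm L}+\{h_f,f^{\rm L}\}+\{V\star\rho_{f^{\rm L}},f\}=\Qq(f),\qquad f^{\rm L}(0)=0 .
\end{equation}
Along the flow, (\ref{lin}) is a Volterra equation without loss of derivatives. Hence $f^{\rm L}$ exists on $[0,T]$, is smooth and is supported in $\mathcal K_t$.

\begin{defn}
The solution $f$ is \emph{free of recollisions} if, for almost every $(t,x,\xi_1,\xi_2)$ with $t\le T$ and $(x,\xi_1),(x,\xi_2)\in\mathcal K_t$, the points $Z_{s,t}(x,\xi_1)$ and $Z_{s,t}(x,\xi_2)$ have different positions for all $s\in[0,t)$.
\end{defn}

A second meeting imposes three equations on the single unknown $s$. The condition excludes exact refocusing, such as that of an isotropic harmonic oscillator.

\begin{thm}\label{main}
Assume $(\mathbb A)$, $(\mathbb D)$ and $(\mathbb S)$. For $a\in C_b^\infty(\R^6)$ and $t\in[0,T]$ define $r_N(t,a)$ by
\[
\tr\Big(\Op(a)\big(R_{N:1}(t)-R_\hbar(t)\big)\Big)=\frac{\log(1/\hbar)}{N}\left(\int_{\R^6}a\,f^{\rm L}(t)\,dxd\xi+r_N(t,a)\right).
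\]
The following hold as $N\to\infty$, uniformly in $t$ and for $a$ in bounded subsets of $C_b^\infty$.
\begin{enumerate}
\item[(i)] $r_N=O(1)$ on $[0,T]$.
\item[(ii)] There is $T_0\in(0,T]$, depending only on $A$, $V_{\rm ext}$ and $f$, such that $r_N=O(\Lambda^{-1/4})$ on $[0,T_0]$.
\item[(iii)] If $f$ is free of recollisions, then $r_N\to0$ on $[0,T]$.
\end{enumerate}
\end{thm}

The Hartree flow is isospectral, so any change in the spectrum of $R_{N:1}$ is due to correlations. For this quantity the Landau operator gives the leading term. Set
\[
\mathcal C_F(R):=(2\pi\hbar)^3\,\tr\,F\big((2\pi\hbar)^{-3}R\big),
\]
which is the quantum counterpart of $\int F(f)\,dxd\xi$.

\begin{thm}\label{casimir}
Assume $(\mathbb A)$, $(\mathbb D)$ and $(\mathbb S)$. Let $F\in C^\infty(\R)$ be real, with $F(0)=0$ and $F',F''$ bounded. If $t\le T_0$, or if $t\le T$ and $f$ is free of recollisions, then
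\[
\mathcal C_F(R_{N:1}(t))-\mathcal C_F(R^{\ini})=\frac{\log(1/\hbar)}N\left(\int_0^t\!\!\int_{\R^6}F'(f)\,\Qq(f)\,dxd\xi ds+o(1)\right).
\]
\end{thm}

\begin{cor}\label{rate}
Assume $(\mathbb A)$, $(\mathbb D)$ and $(\mathbb S)$. There is $c>0$ such that for all sufficiently small $t>0$
\[
\liminf_{N\to\infty}\frac N{\log(1/\hbar)}\|R_{N:1}(t)-R_\hbar(t)\|_1\ge ct .
\]
In particular, no bound $C/N$ with $C$ independent of $\hbar$ holds for any of these initial data.
\end{cor}

\begin{rem}
The function $f+\nu f^{\rm L}$ solves the Vlasov--Poisson--Landau equation up to an error $O(\nu^2)$. Thus Theorem \ref{main} justifies the collision term to first order in $\nu$, on the time scale of plasma oscillations. It does not reach the relaxation time $1/\nu$. Nor does it cover $\hbar\le N^{-1/2}$, so uniformity of the Coulomb mean field limit over all $\hbar\in(0,1]$ is not settled here. The comparison is made with $R_\hbar$ because, in the range $(\mathbb S)$, the reversible corrections of order $\hbar^2$ contained in $R_\hbar$ are larger than $\nu$.
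\end{rem}

\begin{rem}
Factorized data correspond to Maxwell--Boltzmann statistics, as in \cite{GMP,GP}. These are appropriate for a non-degenerate plasma, that is for $\hbar\ll N^{-1/3}$, a regime which $(\mathbb S)$ allows.
\end{rem}

We close this section with some conventions. We take $N$ large, and constants do not depend on $N$ or $\hbar$. A quantity is \emph{negligible} if it is $O(\hbar^\infty)$, which by $(\mathbb S)$ is the same as $O(N^{-\infty})$. A \emph{symbol} is a family of functions, possibly depending on $\hbar$ and on other parameters, which is bounded in $C^\infty$ and supported in a fixed compact set. For time dependent symbols this includes time derivatives. All estimates are uniform over such families. The letter $\Ee$ stands for any quantity which, uniformly in time, is
\begin{equation}\label{E}
O(\Lambda)\ \text{on }[0,T],\qquad O(\Lambda^{3/4})\ \text{on }[0,T_0],\qquad o(\Lambda)\ \text{on $[0,T]$ if $f$ is free of recollisions}.
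\end{equation}

We use the standard Weyl calculus on $\R^n$, $n=3,6$; see \cite{DS}. The map $\Op_2:=(2\pi\hbar)^{n/2}\Op$ is an isometry from $L^2$ onto the Hilbert--Schmidt operators. One has $\|\Op(a)\|\le C$ on bounded subsets of $C_b^\infty$, and $\|\Op(a)\|_1\le C\hbar^{-n}$ on bounded subsets of the Schwartz space $\mathcal S$. Suppose that one of $a,b$ is bounded in $\mathcal S$ and that all derivatives of the other grow at most like a fixed polynomial. Then the Moyal product $a\#b$ is bounded in $\mathcal S$, and its expansion in powers of $\hbar$ holds in $\mathcal S$. The terms of the expansion are local. Hence, up to an error negligible in $\mathcal S$, we may assume that $a\#b$ is supported in $\mathrm{supp}\,a\cap\mathrm{supp}\,b$.

Finally, $V(x)=\int\widehat V(k)e^{ik\cdot x}dk$ with $\widehat V(k)=\pm(2\pi^2|k|^2)^{-1}$. Fix a radial $\chi_0\in C_c^\infty(\{|k|<1\};[0,1])$ equal to $1$ for $|k|\le\frac12$, and define $V_N$ by $\widehat{V_N}(k):=\widehat V(k)\chi_0(N^{-10}k)$. By Lemma \ref{cut}, replacing $V$ by $V_N$ in $\mathscr H_N$ changes $R_N$ by $O(N^{-3})$ in trace norm, and $|V_N(x)|\le C/|x|$. \emph{In Sections \ref{s3}--\ref{s7} we make this replacement and write $V$ for $V_N$.} The interaction is then bounded, and all integrals in $k$ extend over a set of polynomial size. Hardy's inequality will be used in its diamagnetic form
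\begin{equation}\label{Hardy}
\big\||x-y|^{-1}\psi\big\|_{L^2_x}\le\frac2\hbar\|\Pi\psi\|_{L^2},\qquad y\in\R^3 .
\end{equation}

\section{The Hartree Solution and its Linearization}\label{s3}

Let $\Kk\simeq L^2(\R^6)$ be the Hilbert space of Hilbert--Schmidt operators on $\Hh$. Define the self-adjoint operator $D\ge1$ on $\Kk$ by
\[
\|Du\|^2=\|(1+H_0)^{1/2}u\|_2^2+\|u(1+H_0)^{1/2}\|_2^2 .
\]
A vector $\Sigma\in\Kk\otimes\Kk$ will be viewed in two ways. It is a Hilbert--Schmidt operator on $\Hh\otimes\Hh$, and it is the integral kernel of an operator on $\Kk$. The Hilbert--Schmidt norms agree. Expressions such as $\|D\Sigma\|_4$ refer to the second point of view.

\begin{lem}\label{approx}
There is a real symbol $g_\hbar(t)=g(t)+O(\hbar)$ supported in $\mathcal K_t$, where $g(t):=g^{\ini}\circ Z_{0,t}$, such that $\varphi:=\Op_2(g_\hbar)$ satisfies $\|\varphi\|_2=1$, $\varphi(0)^2=R^{\ini}$ and
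\[
\partial_t\varphi+\frac i\hbar[H(t),\varphi]=\Op_2(r),\qquad H(t):=H_0+V\star\rho_{\varphi(t)^2},
\]
with $r$ negligible in $\mathcal S$.
\end{lem}

\begin{proof}
The density of $\varphi^2$ is $\rho_{g_\hbar\#g_\hbar}$. It is a Schwartz function, so the cutoff in $V$ has a negligible effect on $H(t)$. Insert a formal series $\sum_j\hbar^jg_j$ with $g_0=g$ into the equation. Since $g^2=f$, the equation holds at order $0$. At order $j\ge1$ it reads
\[
\partial_tg_j+\{h_f,g_j\}+2\{V\star\rho_{gg_j},g\}=s_j,\qquad g_j(0)=0,
\]
where $s_j$ is real, smooth, supported in $\mathcal K_t$ and determined by $g_0,\dots,g_{j-1}$. This is solved like (\ref{lin}). Take a Borel sum. By the equation its $L^2$ norm is $1+O(\hbar^\infty)$, with negligible time derivatives, and we normalize it.
\end{proof}

Let $U(t,s)$ be the propagator of $H(t)$. The potential $V\star\rho_{\varphi^2}$ and its time derivative are bounded, so differentiating the energy gives
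\begin{equation}\label{energy}
\|(1+H_0)^{1/2}U(t,s)(1+H_0)^{-1/2}\|\le C .
\end{equation}
We use Egorov's theorem in the following form. For each symbol $c$ there is a symbol $c_{t,s}=c+O(|t-s|)$, supported in $Z_{t,s}(\mathrm{supp}\,c)$, such that $U(t,s)\Op(c)U(s,t)-\Op(c_{t,s})$ is negligible in trace norm, even after multiplication by $(1+H_0)^{1/2}$ on either side. Indeed, the transport equations are solved on a compact set, their residual is negligible in $\mathcal S$, and one concludes by Duhamel's formula and (\ref{energy}). The same applies to two particles, and to Hamiltonians translated in momentum by a bounded vector.

Write $e_k:=e^{ik\cdot x}$. We call $(u_k)_{k\in\R^3}\subset\Kk$ a \emph{standard family} if
\[
u_k=e_{\pm k}\Op_2(r_k)+\Op_2(r_k')e_{\pm k}
\]
with $r_k,r'_k$ bounded in $\mathcal S$.

\begin{lem}\label{bessel}
If $(u_k)$ and $(u_k')$ are standard families and $1\le r\le\infty$, then
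\begin{equation}\label{bes}
\Big\|\int m(k)u_k\,dk\Big\|_{\Kk}\le C\|m\|_{L^2},\qquad
\Big\|\int m(k)|u_k\ra\la u_k'|\,dk\Big\|_r\le C\|m\|_{L^r}.
\end{equation}
Both bounds remain true if $u_k$ is replaced by $\la\hbar k\ra^{-1}Du_k$, or $u_k'$ by its complex conjugate.
\end{lem}

\begin{proof}
We have
\[
\la e_k\Op_2(r_k),e_{k'}\Op_2(r_{k'})\ra=\int e^{i(k'-k)\cdot x}\,r_{k'}\#\overline{r_k}\,dxd\xi=O(\la k-k'\ra^{-4}),
\]
and likewise with the exponentials on the right. Schur's test gives the first bound. The first bound implies the second for $r=\infty$. The case $r=1$ follows from $\|u_k\|_\Kk+\|u'_k\|_\Kk\le C$, and the general case by interpolation.

Next, $\|Du\|\le C\sum_z(\|zu\|_2+\|uz\|_2)$, where $z$ runs over $1$, $x_j$ and $-i\hbar\partial_j$. The families $\la\hbar k\ra^{-1}zu_k$ and $\la\hbar k\ra^{-1}u_kz$ are standard, which gives the assertion about $D$. Complex conjugation preserves the two properties used above.
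\end{proof}

We need two operators on $\Kk\otimes\Kk$. With $V_{12}:=V(x_1-x_2)$ and a real time dependent symbol $a$, they are
\[
w\Sigma:=\frac1\hbar[V_{12},\Sigma],\qquad O_a\Sigma:=\frac i\hbar\big[V_{12},\Op(a)_1+\Op(a)_2\big]\Sigma .
\]
We use the same notation for an operator on $\Hh$ or $\Hh\otimes\Hh$ and for left multiplication by it. Let $\pi$ be the orthogonal projection of $\Kk$ onto $\mathbb C\varphi$, let $\pi^\perp:=1-\pi$ and $\Kk_\perp:=\pi^\perp\Kk$. For $Y\in\{w,O_a\}$ define $\overline Y$ by $\pi_2Y\pi_2=\overline Y\otimes\pi$, and set
\[
\widetilde Y:=Y-\overline Y_1-\overline Y_2+\la\varphi,\overline Y\varphi\ra,\qquad\text{so that}\qquad \pi_1\widetilde Y\pi_1=\pi_2\widetilde Y\pi_2=0 .
\]
Since $\varphi=\varphi^*$, we have $\overline wu=\hbar^{-1}[V\star\rho_{\varphi^2},u]$ and $\la\varphi,\overline w\varphi\ra=0$. Moreover
\begin{equation}\label{Obar}
\overline{O_a}=\frac i\hbar[V\star\rho_{\varphi^2},\Op(a)]+\psi_a^\hbar,\qquad \psi^\hbar_a:=V\star\rho_{\frac i\hbar[\Op(a),\varphi^2]} ,
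\end{equation}
where $\psi_a^\hbar=\psi_a+O(\hbar)$ in $C_b^\infty$, with $\psi_a:=V\star\rho_{\{a,f\}}$. Define the operator $K_Y$ on $\Kk_\perp$ and the vector $\Sigma_Y\in\Kk_\perp\otimes\Kk_\perp$ by
\[
\la u,K_Yu'\ra:=\la u\otimes\varphi,Y\,\varphi\otimes u'\ra,\qquad \Sigma_Y:=\widetilde Y\varphi^{\otimes2}=\pi_1^\perp\pi_2^\perp Y\varphi^{\otimes 2} .
\]

\begin{lem}\label{kernels}
For $Y\in\{w,O_a\}$ and every Hilbert--Schmidt operator $B$ on $\Hh$,
\begin{gather}
\|DK_Y\|_4+\|D\Sigma_Y\|_4\le C,\qquad \|\Sigma_Y\|_2\le C\hbar^{-1/2},\label{k1}\\
\|BK_Y\|_2+\|B\Sigma_Y\|_2\le C\hbar\|B\|_2,\label{k2}\\
\|\widetilde Y\pi_2\|\le C\hbar^{-1},\qquad \|\widetilde wD_1^{-1}\|+\|\widetilde{O_a}\|\le C\hbar^{-2}.\label{k3}
\end{gather}
On the left of (\ref{k2}), $B$ acts on $\Kk$ by left multiplication.
\end{lem}

\begin{proof}
Insert $V_{12}=\int\widehat V(k)\,e_k\otimes e_{-k}\,dk$ and use the Leibniz rule for commutators. Note that
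\[
[e_k,\Op(c)]=e_k\Op\big(c(x,\xi)-c(x,\xi+\hbar k)\big).
\]
Consequently the families
\[
e_k\varphi,\qquad \varphi e_k,\qquad \frac{\la\hbar k\ra}{\hbar|k|}[e_k,\varphi],\qquad \frac{\la\hbar k\ra}{\hbar|k|}[e_k,\Op(a)]\varphi
\]
are standard. (For $|\hbar k|\ge1$, treat the two terms of each commutator separately.) Up to the projections $\pi^\perp$ and a complex conjugation, $K_Y$ and $\Sigma_Y$ are therefore finite sums of operators $\int m(k)|u_k\ra\la u'_k|\,dk$ with
\[
|m(k)|\le C|k|^{-1}\la\hbar k\ra^{-1}.
\]
Here $\|m\|_{L^2}\le C\hbar^{-1/2}$, and $\la\hbar k\ra m$ is bounded in $L^1+L^4$. Since $D\pi^\perp D^{-1}$ is bounded, Lemma \ref{bessel} gives (\ref{k1}).

As an operator on $\Hh$, each $u_k$ has norm $O(\hbar^{3/2})$, and so does $\varphi$. By the first bound in (\ref{bes}) applied to $(u_k')$,
\[
\Big\|\int m(k)|Bu_k\ra\la u_k'|\,dk\Big\|_2^2\le C\int|m(k)|^2\|Bu_k\|_\Kk^2\,dk\le C\hbar^{2}\|B\|_2^2 .
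\]
The projection $\pi$ contributes $O(\hbar^{3/2}\|B\|_2)$. This proves (\ref{k2}).

If $\rho$ is the density of $\varphi^2$ or of $\Op(a)\varphi^2\Op(a)$, then $\||V|^2\star\rho\|_{L^\infty}\le C$. This gives the first bound in (\ref{k3}). The second follows from (\ref{Hardy}) and $\|\Pi\,\Op(a)\|\le C$.
\end{proof}

\begin{lem}\label{stab}
$\|R_\hbar(t)-\varphi(t)^2\|_1$ is negligible, uniformly on $[0,T]$.
\end{lem}

\begin{proof}
In this proof $V$ has no cutoff, which affects neither Lemma \ref{approx} nor the bound on $m$ above. Write $R_\hbar=u^2$, where $u(t)$ is $\varphi(0)$ conjugated by the Hartree propagator, and put $d:=u-\varphi$. Then
\[
\frac d{dt}\|d\|_2\le\frac1\hbar\big\|[V\star(\rho_{d\varphi}+\rho_{\varphi d}+\rho_{d^2}),\varphi]\big\|_2+O(\hbar^\infty).
\]
By Lemma \ref{bessel}, the vector $\hbar^{-1}[V\star\rho_{d\varphi},\varphi]=\hbar^{-1}\int\widehat V(k)\la e_k\varphi,d\ra[e_k,\varphi]\,dk$ has norm at most $C\|d\|_2$. The same holds for $\rho_{\varphi d}$. The term with $\rho_{d^2}$ is at most $C\hbar^{-1}\|d\|_2^2$, because $\sup_y\|V(\cdot-y)\varphi\|_2\le C$. Since $d(0)=0$, Gronwall's inequality and a continuity argument show that $\|d\|_2$ is negligible.
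\end{proof}

\section{The Coulomb Logarithm}\label{s4}

This section concerns two particles moving independently in the mean field. Vectors of $\Kk\otimes\Kk$ are regarded as operators on $L^2(\R^6)$, and $\|\Sigma\|_D^2:=\|D_1\Sigma\|_2^2+\|D_2\Sigma\|_2^2$. We set
\[
\bH:=H\otimes1+1\otimes H,\qquad \bU:=U\otimes U,\qquad E_k:=e^{ik\cdot y},
\]
where $y:=x_1-x_2$ is the relative position. The relative velocity is $v:=\xi_1+A(x_1)-\xi_2-A(x_2)$. We write $c^p$ for the function $c$ evaluated at $(\xi_1+p,\xi_2-p)$. With $p=\hbar k$,
\begin{equation}\label{shift}
E_{-k}\Op(c)E_k=\Op(c^p),\qquad E_{-k}\bH E_k=\bH+\Op(p\cdot v+|p|^2).
\end{equation}
Fix a compact set $\mathcal M\subset\R^{12}$ and a number $p_0\ge1$.

\subsection{Decay of Correlations}

For symbols $c,c'$ supported in $\mathcal M$, for $|\hbar k|,|\hbar k'|\le p_0$ and for $\tau:=t-s\ge0$, put
\begin{gather*}
I:=\big\la E_k\Op_2(c),\ \bU(t,s)E_{k'}\Op_2(c')\bU(s,t)\big\ra,\\
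I^0:=\int_{\R^{12}}e^{i(k'-k)\cdot y-i\tau k'\cdot v}\,\overline c\,c',\qquad \mu:=|k-k'|+\tau|k'| .
\end{gather*}

\begin{lem}\label{decay}
There is $\tau_0\in(0,1]$, depending on $c,c'$ only through $\mathcal M$, such that for $\tau\le\tau_0$ and every $M$
\[
|I|+|I^0|\le C_M\la\mu\ra^{-M},\qquad |I-I^0|\le C_M\big(\tau+\hbar\la k'\ra\big)^{1/2}\la\mu\ra^{-M}.
\]
\end{lem}

\begin{proof}
The functions $y$ and $v$ are part of a global system of coordinates. Hence the bound on $I^0$ holds, and in fact for all $k,k'\in\R^3$. Since $\hbar\mu\le C$, negligible errors can be ignored in what follows. Write $p=\hbar k$ and $p'=\hbar k'$.

\textbf{Step 1. A commutation relation.} Let $\bU':=E_{-k'}\bU E_{k'}$, and consider the unitary operator $\Theta:=E_{k'-k}\bU'(t,s)\bU(s,t)$. The linear form
\[
u(d):=(2\pi\hbar)^6\,\tr\big(\Theta\,\Op(d)\big)
\]
is bounded on symbols. By Egorov's theorem $I=u(d)$ for a symbol $d$ supported in $\mathcal M$.

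Let $\zeta_1,\dots,\zeta_6\in C_c^\infty(\R^{12})$ be real and equal to the components of $(x_1,\xi_1)$ on the $4p_0$-neighborhood of $\mathcal M$. For $B=\Op(\zeta_j^{p'-p})$, Duhamel's formula and (\ref{shift}) give
\[
\bU'(s,t)B\bU'(t,s)-\bU(s,t)B\bU(t,s)=\int_s^t\bU'(s,r)\,\frac i\hbar\big[\Op(p'\cdot v),\bU(r,t)B\bU(t,r)\big]\bU'(r,s)\,dr .
\]
Egorov's theorem then yields $\Theta^*\Op(\zeta_j)\Theta=\Op(\zeta_j+\hbar\theta_j)$ with $\theta_j$ real and
\[
\hbar\theta_j=\zeta_j^{p'-p}-\zeta_j+\tau\{p'\cdot v,\zeta_j^{p'-p}\}+O\big(\tau|p'|(\tau+\hbar)\big)
\]
in the sense of symbols. In particular $\vartheta_j:=\theta_j/\mu$ is a symbol. Near $\mathcal M$ we have
\[
(\theta_1,\theta_2,\theta_3)=\tau k'+O\big(\tau|k'|(\tau+\hbar)\big),\qquad (\theta_4,\theta_5,\theta_6)=k'-k+O(\tau|k'|).
\]
Thus $|\vartheta|$ is bounded below near $\mathcal M$ if $\tau_0$ is small.

\textbf{Step 2. Integration by parts.} Suppose $\mu\ge1$. By Step 1 and the cyclicity of the trace, for every symbol $d$,
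\[
\hbar\,u(\theta_j\#d)=u(d\#\zeta_j-\zeta_j\#d).
\]
If $d$ is supported in $\mathcal M$, put $d_j:=d\,\vartheta_j/|\vartheta|^2$. Then $d=\sum_j\vartheta_j\#d_j+\hbar d'$ for a symbol $d'$, and hence
\[
u(d)=\mu^{-1}u(d''),\qquad d'':=\hbar^{-1}\sum_j(d_j\#\zeta_j-\zeta_j\#d_j)+\hbar\mu\,d' .
\]
Again $d''$ is a symbol supported in $\mathcal M$. Iterating, we get $|I|\le C_M\la\mu\ra^{-M}$.

\textbf{Step 3. The leading term.} The operator $G(t):=\bU'(t,s)\Op_2(c')\bU(s,t)$ solves
\[
\partial_tG=-\frac i\hbar[\bH,G]-i\,\Op(k'\cdot v+\hbar|k'|^2)\,G .
\]
This evolution preserves the Hilbert--Schmidt norm. The operator $G^0:=\Op_2(e^{-i\tau k'\cdot v}c')$ has the same initial value. It solves the same equation up to an error of norm at most $C(1+\hbar|k'|^2)\la\tau k'\ra^{M_0}$, for some fixed $M_0$. Therefore
\[
\|G-G^0\|_2\le C(\tau+\hbar|k'|)\la\mu\ra^{M_0+1}.
\]
Now $I=\la E_{k-k'}\Op_2(c),G\ra$, and $E_{k-k'}\Op(c)=\Op(e^{i(k-k')\cdot y}c^{(p'-p)/2})$. It follows that $|I-I^0|\le C(\tau+\hbar\la k'\ra)\la\mu\ra^{M_0+1}$. The geometric mean of this bound and the first one is the second claim.
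\end{proof}

Let $b(t,p,\cdot)$ be a $\mathbb C^3$-valued symbol in all its variables, supported in $\{|p|\le p_0\}\times\mathcal M$. Define
\[
S[b](t):=\int\widehat V(k)\,E_k\,\Op_2\big(ik\cdot b(t,\hbar k,\cdot)\big)\,dk .
\]
This is a quantization of $\nabla V(y)\cdot b$. For two such symbols set
\[
\Bb_t(b,b'):=\int_{\R^9}\mathsf B(\xi_1-\xi_2)\,\overline{b}\cdot b'\,\Big|_{p=0,\ x_1=x_2=x}\,dxd\xi_1d\xi_2 .
\]
For a time dependent vector $\Sigma$ we write $\Sigma^\circ(t):=\bU(0,t)\Sigma(t)\bU(t,0)$. The next lemma is the quantum version of (\ref{auto}).

\begin{lem}\label{corr}
For $\tau=t-s\in[0,\tau_0]$ one has $|\la S[b]^\circ(t),S[b']^\circ(s)\ra|\le C/(\tau+\hbar)$. If moreover $\tau\ge\hbar$, then
\[
\la S[b]^\circ(t),S[b']^\circ(s)\ra=\frac1\tau\Big(\Bb_t(b,b')+O\big((\tau+\hbar/\tau)^{1/2}\big)\Big).
\]
\end{lem}

\begin{proof}
The scalar product equals $\iint\widehat V(k)\widehat V(k')|k||k'|\,I\,dkdk'$, where $I$ is formed with
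\[
c=i\frac{k}{|k|}\cdot b(t,\hbar k),\qquad c'=i\frac{k'}{|k'|}\cdot b'(s,\hbar k').
\]
The cutoff in $\widehat V$ is inactive on the support of the integrand, so we drop it. Since $\int|k|^{-1}\la k-k'\ra^{-4}dk\le C\la k'\ra^{-1}$, Lemma \ref{decay} bounds the integral by
\[
C\int_{|k'|\le p_0/\hbar}|k'|^{-2}\la\tau k'\ra^{-4}\,dk'\le\frac C{\tau+\hbar}.
\]

Let $\tau\ge\hbar$. We make three replacements. First we replace $I$ by $I^0$, which by the same computation costs $C\tau^{-1}(\tau+\hbar/\tau)^{1/2}$.

Next we replace $b(t,\hbar k)$ and $b'(s,\hbar k')$ by $b(t,0)$ and $b'(t,0)$. For all $k,k'\in\R^3$ this changes $I^0$ by at most $C_M(\tau+\hbar|k|+\hbar|k'|)\la\mu\ra^{-M}$. The cost is $C\tau^{-1}(\tau+\hbar/\tau)$.

Finally we replace $\widehat V(k)k$ by $\widehat V(k')k'$. Their difference has modulus $C|k-k'|/(|k||k'|)$, so the cost is at most
\[
C\int|k'|^{-2}\la k'\ra^{-1}\la\tau k'\ra^{-4}\,dk'\le C\log(2/\tau).
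\]
By Fourier inversion, the integral over $k$ now restricts the integrand to $y=0$. What remains is the integral of $\overline b\otimes b'$ against the tempered distribution
\[
(2\pi)^3\int\widehat V(k')^2\,k'\otimes k'\,e^{-i\tau k'\cdot v}\,dk'=2\pi\,(\nabla^2|\cdot|)(\tau v)=\frac{\mathsf B(v)}\tau .
\]
It remains to note that $v=\xi_1-\xi_2$ when $y=0$.
\end{proof}

\subsection{Integration in Time}

\begin{defn}\label{source}
A \emph{collision source with symbol $b$} is a time dependent vector
\[
\Sigma=S[b]+\Sigma_{\rm h}+\Sigma_{\rm r}
\]
such that $b(t,0,\cdot)$ is supported in $\mathcal K_t\times\mathcal K_t$ and, for all $s,t\in[0,T]$,
\[
\|\Sigma_{\rm r}(t)\|_D\le C,\qquad \|\Sigma_{\rm h}(t)\|_2\le C\hbar^{-1/2},\qquad \Big\|\int_s^t\Sigma_{\rm h}^\circ(r)\,dr\Big\|_D\le C\hbar^{1/2}.
\]
\end{defn}

\begin{lem}\label{aresources}
Let $\nabla_-:=\nabla_{\xi_1}-\nabla_{\xi_2}$ and $\mathbf a:=a\otimes1+1\otimes a$. If $p_0$ and $\mathcal M$ are large enough, depending only on the supports of $a$ and $f$, then $\Sigma_{O_a}$ and $-i\Sigma_w$ are collision sources. Their symbols $b$ and $b'$ satisfy
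\[
b|_{p=0}=-(g\otimes g)\nabla_-\mathbf a+O(\hbar),\qquad b'|_{p=0}=\nabla_-(g\otimes g)+O(\hbar).
\]
Consequently
\begin{equation}\label{weak}
\Bb_t(b,b')=\int_{\R^6}a\,\Qq(f)\,dxd\xi+O(\hbar).
\end{equation}
\end{lem}

\begin{proof}
The vectors $D\overline w\varphi$ and $D\overline{O_a}\varphi$ are bounded. So we may put $\Sigma_Y-Y\varphi^{\otimes2}$ into $\Sigma_{\rm r}$, together with all negligible errors. Let $G:=g_\hbar\otimes g_\hbar$, so that $\varphi^{\otimes2}=\Op_2(G)$. Split $\widehat V$ into $\widehat V(k)\chi_0(\hbar k/p_0)$ and a remainder $\widehat V_{\rm h}$.

\textbf{Step 1. Bounded momentum transfer.} By (\ref{shift}),
\[
\frac1{i\hbar}[E_k,\Op(c)]=E_k\,\Op\Big(ik\cdot\int_0^1(\nabla_-c)^{\sigma p}\,d\sigma\Big).
\]
Hence the first part of $\widehat V$ contributes $S[b]$ and $S[b']$, where
\[
b=-\chi_0(p/p_0)\Big(\int_0^1(\nabla_-\mathbf a)^{\sigma p}d\sigma\Big)\#G,\qquad b'=\chi_0(p/p_0)\int_0^1(\nabla_-G)^{\sigma p}d\sigma .
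\]
Since $g^2=f$, up to $O(\hbar)$ the quantity $\Bb_t(b,b')$ equals $-\frac12\int\mathsf B\,\nabla_-\mathbf a\cdot\nabla_-(f\otimes f)\,dxd\xi_1d\xi_2$. This is the weak form of (\ref{LandauOp}), and (\ref{weak}) follows.

\textbf{Step 2. Large momentum transfer.} Take $p_0$ so large that, for $|p|\ge p_0/2$, the supports of $\mathbf a^p$ and $G$ are disjoint and
\[
\omega:=p\cdot v+|p|^2\ge\tfrac12|p|^2\quad\text{near }\mathrm{supp}\,G .
\]
Then $\Op(\mathbf a)E_k\Op_2(G)$ is negligible. The other terms containing $\widehat V_{\rm h}$ are, up to constant factors and adjoints, of the form
\[
\Sigma_{\rm h}=\frac1\hbar\int\widehat V_{\rm h}(k)E_k\Op_2(c)\,dk,
\]
with a symbol $c$ supported in $\mathrm{supp}\,G$. The first bound in (\ref{bes}) and its version with $D$ hold for two particles, with the same proof. As $\|\widehat V_{\rm h}\|_{L^2}\le C\hbar^{1/2}$, we get $\|\Sigma_{\rm h}\|_2\le C\hbar^{-1/2}$.

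Now let $X:=\int\widehat V_{\rm h}(k)E_k\Op_2(c/\omega)\,dk$. By (\ref{shift}),
\[
\partial_tX+\frac i\hbar[\bH,X]=i\Sigma_{\rm h}+X',\qquad X'=\int\widehat V_{\rm h}(k)E_k\Op_2(r_k)\,dk,
\]
where $|p|r_k$ is bounded in $\mathcal S$. Here we used that $c/\omega=O(|p|^{-2})$ and $\omega\#(c/\omega)-c=O(\hbar|p|^{-1})$ in $\mathcal S$. Hence $\|X\|_D+\|X'\|_D\le C\hbar^{1/2}$. Since $\partial_tX^\circ=i\Sigma_{\rm h}^\circ+X'^\circ$, the last bound of Definition \ref{source} follows from (\ref{energy}).
\end{proof}

In Section \ref{s6}, Lemma \ref{aresources} will be needed only for symbols $a$ supported in one compact set, which depends only on $A$, $V_{\rm ext}$ and $f$. This fixes $p_0$, $\mathcal M$ and $\tau_0$, and we set $T_0:=\min(\tau_0,T)$.

\begin{prop}\label{log}
Let $\Sigma,\Sigma'$ be collision sources with symbols $b,b'$. Then for all $s,t\in[0,T]$
\begin{gather}
\Big\|\int_s^t\Sigma^\circ(r)\,dr\Big\|_D\le C\Lambda^{1/2},\label{log1}\\
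\int_0^t\!\!\int_0^r\la\Sigma^\circ(r),\Sigma'^\circ(s)\ra\,dsdr=\Lambda\int_0^t\Bb_r(b,b')\,dr+\Ee .\label{log2}
\end{gather}
\end{prop}

\begin{proof}
\textbf{Step 1. Proof of (\ref{log1}).} Put
\[
n(b):=\sup_{|m|\le1}\Big\|\int_0^Tm(r)S[b]^\circ(r)\,dr\Big\|_2 .
\]
Divide $[0,T]$ into intervals of length at most $\tau_0$, and on each of them expand the square of the norm. Lemma \ref{corr} gives
\begin{equation}\label{nb}
n(b)^2\le C_0\Lambda\int_0^T\Bb_r(b,b)\,dr+C,
\end{equation}
where $C_0$ depends only on $T/\tau_0$.

By (\ref{shift}) and Egorov's theorem there is $\chi\in C_c^\infty(\R^{12})$ such that $(1-\Op(\chi))S[b]^\circ$ and $S[b]^\circ(1-\Op(\chi))$ are negligible, even after multiplication by $(1+H_0)_j^{1/2}$ on the same side. So for time integrals of $S[b]^\circ$ the norms $\|\cdot\|_D$ and $\|\cdot\|_2$ are comparable, up to a negligible error. The terms $\Sigma_{\rm h}$ and $\Sigma_{\rm r}$ are controlled by Definition \ref{source}.

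\textbf{Step 2. Short time lags.} Consider the terms of (\ref{log2}) which contain $\Sigma_{\rm h}$ or $\Sigma_{\rm h}'$. Integrating that factor first shows that they are $O(\hbar^{1/2}\hbar^{-1/2})=O(1)$. In the terms which contain $\Sigma_{\rm r}$ or $\Sigma'_{\rm r}$ we integrate the other factor first and get $O(\Lambda^{1/2})$. We may thus assume $\Sigma=S[b]$ and $\Sigma'=S[b']$.

If $t\le\tau_0$, Lemma \ref{corr} shows that the inner integral is $\Lambda\Bb_r(b,b')+O(1+|\log r|)$, and we are done. In general, let $\eta$ be smooth, equal to $0$ on $(-\infty,\tau_0/2]$ and to $1$ on $[\tau_0,\infty)$. The part of the integral with weight $1-\eta(r-s)$ gives the same main term. It remains to estimate
\[
\mathcal L(b,b'):=\int_0^t\!\!\int_0^t\eta(r-s)\,\la S[b]^\circ(r),S[b']^\circ(s)\ra\,dsdr .
\]
On $[-T,T]$ the function $\eta$ is the Fourier transform of an integrable function. Hence
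\begin{equation}\label{Lb}
|\mathcal L(b,b')|\le C\,n(b)\,n(b')=O(\Lambda).
\end{equation}

\textbf{Step 3. Long time lags.} Assume that $f$ is free of recollisions. Let $\mathcal Z$ be the set of $(r,z)\in[0,T]\times\mathcal M$ such that $y=0$ at $z$, and also at some time in $[0,r-\tau_0/2]$ along the pair of characteristics passing through $z$ at time $r$. This set is compact. Its part with $z\in\mathcal K_r\times\mathcal K_r$ is null for the measure $drdxd\xi_1d\xi_2$.

Given $\varepsilon>0$, dominated convergence provides a smooth function $\chi(r,z)$, equal to $1$ near $\mathcal Z$, with $\int\Bb_r(\chi b,\chi b)\,dr\le\varepsilon^2$. Let $\chi_\rho:=\chi_0(y/\rho)$. By compactness, if $\rho$ is small and $r-s\ge\tau_0/2$, the flow from time $s$ to time $r$ carries the support of $\chi_\rho b'(s)$ to a set disjoint from the support of $\chi_\rho(1-\chi)b(r)$. The quantity $I$ is a trace containing the product $\Op(c')\bU(s,r)\Op(\overline c)$. By Egorov's theorem, $\mathcal L(\chi_\rho(1-\chi)b,\chi_\rho b')$ is therefore negligible.

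Each of the other terms in the decomposition of $\mathcal L(b,b')$ contains either $\chi b$ or a symbol vanishing on $\{y=0\}$. For a symbol of the latter kind, (\ref{nb}) gives $n\le C_\varepsilon$. By (\ref{nb}) and (\ref{Lb}),
\[
|\mathcal L(b,b')|\le C\varepsilon\Lambda+C_\varepsilon\Lambda^{1/2}.
\]
Thus $\mathcal L(b,b')=o(\Lambda)$.
\end{proof}

\section{Estimates for the $N$-Body Dynamics}\label{s5}

Let $\Psi(t):=e^{-it\mathscr H_N/\hbar}\varphi(0)^{\otimes N}e^{it\mathscr H_N/\hbar}$. This is a symmetric unit vector in $\Kk^{\otimes N}$, and $R_N=\Psi\Psi^*$. With $L(t)u:=\hbar^{-1}[H(t),u]$, it solves
\begin{equation}\label{Psi}
i\partial_t\Psi=\Big(\sum_jL_j+\frac1{N-1}\sum_{i<j}\widetilde w_{ij}\Big)\Psi .
\end{equation}
The aim of this section is the following intermediate result.

\begin{thm}\label{coll}
For every real time dependent symbol $a$,
\[
J_a(t):=\frac N2\int_0^t\tr\big(\widetilde{O_a}R_{N:2}\big)\,ds=\Lambda\int_0^t\!\!\int_{\R^6}a\,\Qq(f)\,dxd\xi ds+\Ee .
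\]
\end{thm}

The small parameter will be $\epsilon:=\hbar^{-1}N^{-1/2}\le N^{-\delta}$.

\subsection{The Bogoliubov Approximation}

By Lemma \ref{approx}, $i\partial_t\varphi=L\varphi+r$ with $\|Dr\|$ negligible. Since $\|\varphi\|_2=1$, the number $\la\varphi,r\ra$ is real. Add to $L$ the self-adjoint operator $|r\ra\la\varphi|+|\varphi\ra\la r|-\la\varphi,r\ra\pi$, so that $i\partial_t\varphi=L\varphi$ exactly. This changes the solution of (\ref{Psi}) by a negligible amount. It also changes the propagator of $L$ by a negligible amount, both on $\Kk$ and on the domain of $D$.

We now pass to the interaction picture with respect to $L$, without changing notation. Thus $\varphi$ is constant in time and $\Sigma_Y$ stands for $\Sigma_Y^\circ$. By (\ref{energy}), Lemma \ref{kernels} remains valid.

Following \cite{LNS}, identify the symmetric subspace of $\Kk^{\otimes N}$ with the subspace $\{\Nn\le N\}$ of the bosonic Fock space over $\Kk_\perp$, by discarding the factors $\varphi$. Here $\Nn$ is the number operator, and we write $\mathsf a^*,\mathsf a$ for the creation and annihilation operators. Let $\Phi(t)$ correspond to $\Psi(t)$, so that $\Phi(0)$ is the vacuum $\Omega$.

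For a symmetric kernel $\kappa$ and a self-adjoint operator $B$ on $\Kk_\perp$, put
\[
\mathbb P(\kappa):=\frac12\iint\kappa(X,X')\,\mathsf a_X^*\mathsf a_{X'}^*\,dXdX',\qquad \mathbb X(B,\kappa):=d\Gamma(B)+\mathbb P(\kappa)+\mathbb P(\kappa)^*,
\]
and $\|\mathbb X(B,\kappa)\|_*:=\|DB\|_4+\|D\kappa\|_2$. Additive constants are ignored in this norm.

Let $Y\in\{w,O_a\}$, and insert $1=\pi+\pi^\perp$ on both sides of $\widetilde Y$ in each variable. Since $\pi_j\widetilde Y\pi_j=0$, the operator $\frac1{N-1}\sum_{i<j}\widetilde Y_{ij}$ becomes
\begin{equation}\label{G}
\begin{split}
\mathcal G_Y={}&\frac{N-\Nn}{N-1}\,d\Gamma(K_Y)+\frac{\mathbb W_Y}{N-1}\\
&+\Big(\mathbb P(\Sigma_Y)\frac{\sqrt{(N-\Nn)_+(N-\Nn-1)_+}}{N-1}+\mathbb T_Y\frac{\sqrt{(N-\Nn)_+}}{N-1}+\text{adjoint}\Big).
\end{split}
\end{equation}
Here $\mathbb W_Y$ is the second quantization of the two-body operator $\pi_1^\perp\pi_2^\perp\widetilde Y\pi_1^\perp\pi_2^\perp$. The operator $\mathbb T_Y$ is the monomial of type $\mathsf a^*\mathsf a^*\mathsf a$ associated with the map $u\mapsto\pi_1^\perp\pi_2^\perp\widetilde Y(u\otimes\varphi)$. By (\ref{k3}), $\mathbb T_Y$ and $\mathbb T_Y^*$ have norm at most $C\hbar^{-1}(n+1)^{3/2}$ on the $n$-particle sector.

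Formula (\ref{G}) defines $\mathcal G_Y$ on the whole Fock space, and $i\partial_t\Phi=\mathcal G_w\Phi$. Write
\[
\mathcal G_Y=\mathbb X(K_Y,\Sigma_Y)+\mathcal R_Y+\frac{\mathbb W_Y}{N-1},
\]
and expand the square roots in (\ref{G}) in powers of $1/N$. By Lemma \ref{kernels}, for each $J\ge0$ we obtain $\mathcal R_Y=\sum_{j=1}^{J+1}\mathcal R^{(j)}$ with
\begin{equation}\label{Rj}
\|\mathcal R^{(j)}\psi\|\le C_J\,\epsilon^j\,\|(\Nn+1)^{2j}\psi\| ,
\end{equation}
where for $j\le J$ the operator $\mathcal R^{(j)}$ is a polynomial of degree at most $4j$ in $\mathsf a,\mathsf a^*$. Indeed, for $j\le J$ we let $\mathcal R^{(j)}$ consist of the terms of order $N^{-j}$ coming from the quadratic operators, and of the terms of order $N^{1/2-j}$ coming from $\mathbb T_Y$. They have degrees at most $2j+2$ and $2j+1$, and sizes $\hbar^{-1/2}N^{-j}$ and $\epsilon N^{1-j}$, respectively. The last term $\mathcal R^{(J+1)}$ is the Taylor remainder.

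The quartic term $\mathbb W_w/N$ is not small, but its commutators with quadratic operators are.

\begin{lem}\label{quartic}
For $\mathbb X=\mathbb X(B,\kappa)$ one has $\|N^{-1}[\mathbb W_w,\mathbb X]\psi\|\le C\epsilon^2\|\mathbb X\|_*\|(\Nn+1)^2\psi\|$.
\end{lem}

\begin{proof}
The commutator with $d\Gamma(B)$ is the second quantization of $[\widetilde w,B_1+B_2]$, compressed to $\Kk_\perp\otimes\Kk_\perp$. By (\ref{k3}), this two-body operator has norm at most $C\hbar^{-2}\|DB\|$.

If $\psi$ has $n$ particles, then $[\mathbb W_w,\mathbb P(\kappa)]\psi$ is $\frac12\sqrt{(n+1)(n+2)}$ times an orthogonal projection of
\[
\Big(\widetilde w_{n+1,n+2}+\sum_{j\le n}(\widetilde w_{j,n+1}+\widetilde w_{j,n+2})\Big)\psi\otimes\kappa .
\]
Each $\widetilde w$ acts on a variable of $\kappa$. So by (\ref{k3}) each of the $2n+1$ terms has norm at most $C\hbar^{-2}\|D\kappa\|_2\|\psi\|$. The commutator with $\mathbb P(\kappa)^*$ is handled by taking adjoints.
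\end{proof}

Abbreviate $K:=K_w$, $\Sigma:=\Sigma_w$ and $\mathbb H:=\mathbb X(K,\Sigma)$. We recall the following standard facts about quadratic Hamiltonians with bounded $K$ and Hilbert--Schmidt $\Sigma$; see \cite{LNS,NaNa}. The operator $\mathbb H$ generates a unitary propagator $\mathbb U(t,s)$. This propagator preserves the domains of the powers of $\Nn$ and acts linearly on $\mathsf a,\mathsf a^*$. The correlations $\gamma(X,X')=\la\mathsf a_{X'}^*\mathsf a_X\ra$ and $\alpha(X,X')=\la\mathsf a_X\mathsf a_{X'}\ra$ of the state $\mathbb U(t,0)\Omega$ vanish at $t=0$. They satisfy $\alpha\alpha^*=\gamma+\gamma^2$ and
\begin{equation}\label{ga}
i\partial_t\gamma=[K,\gamma]+\Sigma\alpha^*-\alpha\Sigma^*,\qquad
i\partial_t\alpha=\Sigma+K\alpha+\alpha K^{\rm T}+\Sigma\gamma^{\rm T}+\gamma\Sigma .
\end{equation}
The number of quasi-particles is
\begin{equation}\label{NB}
\Nn_t:=\mathbb U(t,0)\,\Nn\,\mathbb U(0,t)=\Nn+2\,\mathbb X(\gamma,-\alpha)+\tr\,\gamma .
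\end{equation}

\begin{lem}\label{bog}
On $[0,T]$ one has
\[
\|\gamma\|+\|\alpha\|\le C,\qquad \|D\gamma\|_2+\|D\alpha\|_2\le C\Lambda^{1/2},\qquad \|\gamma\|_1\le C\Lambda .
\]
\end{lem}

\begin{proof}
By (\ref{k1}), $DK$ and $D\Sigma$ are bounded in operator norm. Integrate (\ref{ga}) in time and apply Gronwall's inequality. In operator norm this gives the first bound. In the norm $\|D\cdot\|_2$ it gives the second, because the source $\int_0^t\Sigma\,ds$ is controlled by (\ref{log1}). Finally $\|\gamma\|_1\le\|\alpha\|_2^2$.
\end{proof}

Let $P_m$ and $P_{\ge m}$ be the spectral projections of $\Nn_t$ on $\{m\}$ and $[m,\infty)$.

\begin{lem}\label{tail}
For each $n\in\mathbb N$ there is $C_n$ such that on $[0,T]$
\[
\|P_{\ge n}\Phi\|\le C_n\Lambda^{C_n}\epsilon^{n/4},\qquad \|(\Nn+1)^n\Phi\|\le C_n\Lambda^{C_n}.
\]
\end{lem}

\begin{proof}
The operator $\mathbb U(0,t)\Nn\mathbb U(t,0)$ is quadratic. Its constant term, its one-body part (in operator norm) and its pairing kernel (in Hilbert--Schmidt norm) are $O(1+\|\gamma\|_1)=O(\Lambda)$. Hence
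\begin{equation}\label{Pm}
\|(\Nn+1)^jP_m\|\le C_{j,m}\Lambda^j .
\end{equation}
Let $\mathcal V:=\mathcal G_w-\mathbb H$. We claim that for $m<n$
\begin{equation}\label{jump}
\|P_{\ge n}\mathcal VP_m\|\le C_n\Lambda^{C_n}\epsilon^{(n-m)/4}.
\end{equation}
A polynomial of degree $d$ in $\mathsf a,\mathsf a^*$ changes $\Nn_t$ by at most $d$. For $\mathcal R_w$, the claim thus follows from (\ref{Pm}) and (\ref{Rj}) with $J=n$. The quartic term contributes only if $n-m\le4$. It commutes with $\Nn$, so (\ref{NB}) gives
\[
P_{\ge n}\mathbb W_wP_m=(\Nn_t-m)^{-1}P_{\ge n}\,[2\mathbb X(\gamma,-\alpha),\mathbb W_w]\,P_m .
\]
Lemmas \ref{quartic} and \ref{bog} now complete the proof of (\ref{jump}).

Put $y_n:=\|P_{\ge n}\Phi\|$. The projections $P_{\ge n}$ are transported by $\mathbb U$, so
\[
\frac d{dt}y_n^2=2\,\mathrm{Im}\,\la P_{\ge n}\Phi,\mathcal V(1-P_{\ge n})\Phi\ra\le2y_n\sum_{m<n}\|P_{\ge n}\mathcal VP_m\|\,y_m .
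\]
Since $y_0=1$ and $y_n(0)=0$ for $n\ge1$, the first bound follows by induction. As $\Phi$ lies in $\{\Nn\le N\}$, for every $n'$ we have
\[
\|(\Nn+1)^n\Phi\|\le\sum_{m<n'}\|(\Nn+1)^nP_m\|+(N+1)^ny_{n'} .
\]
Choosing $n'>4n/\delta$ gives the second bound.
\end{proof}

\subsection{Proof of Theorem \ref{coll}}

\textbf{Step 1. Reduction to a quadratic observable.} Up to a negligible error, $J_a(t)=\int_0^t\la\Phi,\mathcal G_{O_a}\Phi\ra ds$. Put $K_a:=K_{O_a}$, $\Sigma_a:=\Sigma_{O_a}$ and $\mathbb O:=\mathbb X(K_a,\Sigma_a)$. By (\ref{k3}), $\pm\mathbb W_{O_a}/N\le C\epsilon^2\Nn^2$. Together with (\ref{Rj}) for $J=0$ and Lemma \ref{tail}, this gives
\[
J_a(t)=\int_0^t\la\Phi,\mathbb O\Phi\ra\,ds+O(\epsilon\Lambda^C).
\]

\textbf{Step 2. Reduction to the Bogoliubov state.} Define
\[
\mathbb Y(s):=\int_s^t\mathbb U(s,r)\,\mathbb O(r)\,\mathbb U(r,s)\,dr ,
\]
so that $i\partial_s\mathbb Y=[\mathbb H,\mathbb Y]-i\mathbb O$ and $\mathbb Y(t)=0$. Up to a constant, $\mathbb Y=\mathbb X(B,\kappa)$, where
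\begin{align*}
i\partial_sB&=[K,B]+\kappa\Sigma^*-\Sigma\kappa^*-iK_a,\\
i\partial_s\kappa&=K\kappa+\kappa K^{\rm T}-B\Sigma-\Sigma B^{\rm T}-i\Sigma_a .
\end{align*}
We integrate these equations and use (\ref{k1}), the bound (\ref{log1}) for $\Sigma_a$, and H\"older's inequality in the form
\[
\|DB\Sigma\|_2+\|D\Sigma B^{\rm T}\|_2\le2\|DB\|_4\|D\Sigma\|_4 .
\]
Gronwall's inequality yields $\|\mathbb Y(s)\|_*\le C\Lambda^{1/2}$. Differentiating $\la\Phi,\mathbb Y\Phi\ra$, we find
\[
\int_0^t\la\Phi,\mathbb O\Phi\ra\,ds=\la\Omega,\mathbb Y(0)\Omega\ra+i\int_0^t\Big\la\Phi,\Big[\mathcal R_w+\frac{\mathbb W_w}{N-1},\mathbb Y\Big]\Phi\Big\ra\,ds .
\]
The last integral is $O(\epsilon\Lambda^C)$ by (\ref{Rj}) and Lemmas \ref{quartic} and \ref{tail}. Hence
\[
J_a(t)=\int_0^t\Big(\tr(K_a\gamma)+\mathrm{Re}\,\la\Sigma_a,\alpha\ra\Big)dr+O(1).
\]

\textbf{Step 3. Collective effects are of lower order.} By Lemma \ref{bog} and interpolation,
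\[
\|\gamma\|_{4/3}\le C\Lambda^{3/4},\qquad \|\gamma\|_4+\|\alpha\|_4\le C\Lambda^{1/4}.
\]
In view of (\ref{k1}), the first bound gives $|\tr(K_a\gamma)|\le C\Lambda^{3/4}$. The second, together with (\ref{ga}), gives $\partial_t\alpha=-i\Sigma+\alpha'$ with $\|\alpha'\|_2\le C\Lambda^{1/4}$. By Fubini's theorem and (\ref{log1}), the contribution of $\alpha'$ to $J_a(t)$ is
\[
\mathrm{Re}\int_0^t\Big\la\int_s^t\Sigma_a(r)\,dr,\ \alpha'(s)\Big\ra\,ds=O(\Lambda^{3/4}).
\]
We are left with
\[
J_a(t)=\mathrm{Re}\int_0^t\!\!\int_0^r\la\Sigma_a(r),-i\Sigma(s)\ra\,dsdr+O(\Lambda^{3/4}).
\]
The theorem follows from (\ref{log2}) and (\ref{weak}). \hfill$\square$

\section{Convergence of the First Correction}\label{s6}

We return to the Schr\"odinger picture. For $a\in C_b^\infty$ put
\[
\Delta_t(a):=\tr\big(\Op(a)(R_{N:1}(t)-\varphi(t)^2)\big),
\]
so that $\Delta_0=0$ and $\Delta_t(1)=0$.

\begin{proof}[Proof of Theorem \ref{main}]
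By Lemmas \ref{stab} and \ref{cut}, it suffices to show that for real $a^*\in C_b^\infty$
\begin{equation}\label{goal}
N\Delta_t(a^*)=\Lambda\int a^*f^{\rm L}(t)\,dxd\xi+\Ee .
\end{equation}

\textbf{Step 1. Evolution of $\Delta_t$.} Let $a$ be a real time dependent symbol. Equation (\ref{vN}) gives
\[
\frac d{dt}\tr(\Op(a)R_{N:1})=\tr\Big(\big(\Op(\partial_ta)+\tfrac i\hbar[H_0,\Op(a)]\big)R_{N:1}\Big)+\frac12\tr(O_aR_{N:2}).
\]
By Lemma \ref{approx}, the same identity holds for $\varphi^2$ and $\varphi^2\otimes\varphi^2$, up to a negligible error. Subtract the two identities, and express $O_a$ through $\widetilde{O_a}$ and $\overline{O_a}$. By (\ref{Obar}) and the symbolic calculus,
\begin{equation}\label{evol}
\Delta_t(a(t))=\int_0^t\Delta_s(\mathcal D_\hbar a)\,ds+\frac{J_a(t)}N+O(\hbar^\infty),
\end{equation}
where $\Op(\mathcal D_\hbar a):=\Op(\partial_ta)+\frac i\hbar[H(t),\Op(a)]+\psi^\hbar_a$. Moreover
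\[
\mathcal D_\hbar a=\partial_ta+\{h_f,a\}+\psi_a+\hbar a'
\]
with $a'$ bounded in $C_b^\infty$. On the classical side, (\ref{lin}) gives for every smooth $a$
\begin{equation}\label{dual}
\frac d{dt}\int af^{\rm L}=\int\big(\partial_ta+\{h_f,a\}+\psi_a\big)f^{\rm L}+\int a\,\Qq(f).
\end{equation}

\textbf{Step 2. The mass outside the support.} Fix a real $\chi\in C_c^\infty(\R^6)$ equal to $1$ near $\mathcal K_0$, and let $X(t):=U(t,0)\Op(\chi)U(0,t)$. By Egorov's theorem, $2X-X^2=\Op(a)$ up to a negligible error, where $a(t)$ is a real symbol equal to $1$ near $\mathcal K_t$. For this symbol $\psi_a^\hbar$ and $\mathcal D_\hbar a$ are negligible, and $\int a\Qq(f)=0$. Since $(1-X)\varphi$ is negligible, (\ref{evol}) and Theorem \ref{coll} give
\[
\tr\big((1-X)^2R_{N:1}\big)=\Ee/N .
\]

Let $\widetilde\chi(t)$ be a real, smooth, compactly supported function which is transported by the flow and equals $1$ near $Z_{t,0}(\mathrm{supp}\,\chi)$. If $c$ is bounded in $C_b^\infty$, then $B:=\Op((1-\widetilde\chi)c)$ differs from $(1-X)B(1-X)$ by a negligible operator. As $R_{N:1}\ge0$, it follows that
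\begin{equation}\label{out}
\Delta_t\big((1-\widetilde\chi)c\big)=\Ee/N .
\end{equation}

\textbf{Step 3. Duality.} Given $t$ and $a^*$, let $a$ solve
\[
\partial_sa+\{h_f,a\}+\widetilde\chi\,\psi_a=0,\qquad a(t)=\widetilde\chi(t)a^* .
\]
This is again a Volterra equation along the flow. Its solution is a symbol supported in $\mathrm{supp}\,\widetilde\chi$. Since $\widetilde\chi=1$ on the support of $f^{\rm L}$, identity (\ref{dual}) gives
\[
\int_0^t\!\!\int a\,\Qq(f)=\int a^*f^{\rm L}(t).
\]
Also $\mathcal D_\hbar a=(1-\widetilde\chi)\psi_a+\hbar a'$. Combining (\ref{evol}), (\ref{out}) and Theorem \ref{coll}, we obtain
\begin{equation}\label{last}
N\Delta_t(a^*)=\Lambda\int a^*f^{\rm L}(t)+\Ee+\hbar\int_0^tN\Delta_s(a')\,ds .
\end{equation}

Suppose that $|N\Delta_s|\le C(\Lambda+N\hbar^j)$ on bounded subsets of $C_b^\infty$, uniformly in $s$. This is true for $j=0$, and by (\ref{last}) it implies the same statement for $j+1$. Taking $j\ge1/\delta$, we get $N\Delta_s=O(\Lambda)$. So the last term in (\ref{last}) is $O(\hbar\Lambda)$, and (\ref{goal}) follows.
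\end{proof}

\section{The Spectrum of the First Marginal and the Rate of Convergence}\label{s7}

\begin{proof}[Proof of Theorem \ref{casimir}]
\textbf{Step 1. A Hilbert--Schmidt estimate.} We claim that there is a self-adjoint operator $R'$ with
\begin{equation}\label{HS}
\|R_{N:1}-R'\|_1\le\frac CN,\qquad \hbar^{-3}\|R'-\varphi^2\|_2^2\le\frac CN .
\end{equation}
These bounds are invariant under unitary conjugation, so we may use the interaction picture of Section \ref{s5}. We have $\tr(BR_{N:1})=\la\Psi,B_1\Psi\ra$. Inserting $1=\pi_1+\pi_1^\perp$ on both sides of $B_1$ gives
\[
R_{N:1}=\Big(1-\frac{\la\Phi,\Nn\Phi\ra}N\Big)\varphi^2+\beta\varphi+\varphi\beta^*+\frac{\Gamma_N}N .
\]
Here $\beta\in\Kk_\perp$ and the operator $\Gamma_N$ on $\Hh$ are defined by
\[
\la u,\beta\ra=\frac1N\big\la\Phi,\sqrt{(N-\Nn)_+}\,\mathsf a(u)\Phi\big\ra,\qquad \tr(B\Gamma_N)=\la\Phi,d\Gamma(\pi^\perp B\pi^\perp)\Phi\ra .
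\]
Define $\Gamma$ on $\Hh$ by $\tr_\Hh(B\Gamma)=\tr_\Kk(B\gamma)$.

By Lemma \ref{tail}, (\ref{Pm}) and the Cauchy--Schwarz inequality,
\[
\|(\Nn+1)(\Phi-P_0\Phi)\|\le C\Lambda^C\epsilon^{1/8}.
\]
The vector $P_0\Phi$ is a multiple of $\mathbb U(t,0)\Omega$, which has only components with an even number of particles. Hence $\|\beta\|_2\le CN^{-1/2}$, $\|\Gamma_N-\Gamma\|_1\le C$ and $\la\Phi,\Nn\Phi\ra\le C\Lambda$.

In the equation for $\gamma$ in (\ref{ga}), each term begins with $K$ or $\Sigma$, or ends with the adjoint of one of them. So (\ref{k2}) and Lemma \ref{bog} give $\|\Gamma\|_2\le C\hbar\Lambda^{1/2}$. Since $\|\varphi\|\le C\hbar^{3/2}$, the operator $R':=R_{N:1}-N^{-1}(\Gamma_N-\Gamma)$ satisfies
\[
\hbar^{-3}\|R'-\varphi^2\|_2^2\le C\Big(\frac{\Lambda^2}{N^2}+\frac1N+\frac\Lambda{N^2\hbar}\Big).
\]
This proves (\ref{HS}).

\textbf{Step 2. Linearization.} For self-adjoint trace class operators $X,Y$, the inequalities of Lidskii and Klein give
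\begin{gather*}
|\tr(F(X)-F(Y))|\le\|F'\|_{L^\infty}\|X-Y\|_1,\\
\big|\tr\big(F(X)-F(Y)-F'(Y)(X-Y)\big)\big|\le\tfrac12\|F''\|_{L^\infty}\|X-Y\|_2^2 .
\end{gather*}
By the first one, the cutoff in $V$ is harmless. With Lemma \ref{stab} it also gives $\mathcal C_F(\varphi(t)^2)=\mathcal C_F(R^{\ini})+O(\hbar^\infty)$. Using (\ref{HS}) we get
\[
\mathcal C_F(R_{N:1}(t))-\mathcal C_F(R^{\ini})=\tr\Big(F'\big(\Op(g_\hbar)^2\big)(R_{N:1}-\varphi^2)\Big)+O(1/N).
\]
The semi-classical functional calculus \cite[Chapter 8]{DS} gives $F'(\Op(g_\hbar)^2)=\Op(a^*)$, with $a^*=F'(f(t))+O(\hbar)$ in $C_b^\infty$. We apply (\ref{goal}) to $a^*$. Finally, $F'(f)$ is transported by the flow and $\psi_{F'(f)}=0$, so (\ref{dual}) gives
\[
\int F'(f(t))f^{\rm L}(t)=\int_0^t\!\!\int F'(f)\Qq(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{rate}]
We first check that $a:=\Qq(f(0))$ is not identically zero. In non-divergence form,
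\[
\Qq(f)=(\mathsf B\star_\xi f):\nabla_\xi^2f+16\pi^2f^2 .
\]
Choose $x$ with $f(0,x,\cdot)\not\equiv0$. For this $x$ the matrix $\mathsf B\star_\xi f$ is positive definite. If $a$ vanished, $f(0,x,\cdot)$ would be a nonnegative supersolution of a locally uniformly elliptic equation. It has compact support, so this contradicts the strong maximum principle.

By (\ref{lin}), $\int af^{\rm L}(t)=t\|a\|_{L^2}^2+O(t^2)$. Since $\|\Op(a)\|\le C$, the claim follows from Theorem \ref{main}(ii).
\end{proof}

\section{On the Definition of the Dynamics and the Removal of the Cutoff}\label{s8}

The operator $H_0$ is essentially self-adjoint on $C_c^\infty(\R^3)$ by \cite{LeSi}. By (\ref{Hardy}), the Coulomb interaction is infinitesimally bounded with respect to $\sum_j(H_0)_j$, so $\mathscr H_N$ is self-adjoint. The same inequality shows that, for fixed $\hbar$, the Hartree nonlinearity is locally Lipschitz in the norm $\|(1+H_0)^{1/2}u\|_2$, where $R=uu^*$. It also shows that the conserved energy controls this norm. As in \cite{Lu}, equation (\ref{Hartree}) therefore has a unique global solution of finite energy.

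It remains to justify the replacement made in Section \ref{s2}. From now on $V$ is again the exact Coulomb potential.

\begin{lem}\label{cut}
One has $|V_N(x)|\le C/|x|$. If $R_N'$ solves (\ref{vN}) with $V_N$ in place of $V$, then
\[
\sup_{t\le T}\|R_N(t)-R_N'(t)\|_1\le CN^{-3}.
\]
\end{lem}

\begin{proof}
We have $(V-V_N)(x)=N^{10}\phi(N^{10}x)$, where $\widehat\phi=(1-\chi_0)\widehat V$. The function $\phi$ is $O(1/|x|)$ and decays rapidly at infinity. This gives the first claim, as well as
\[
|V-V_N|\le CN^{-10}|x|^{-2}.
\]
Let $\mathscr H_N'$ be the Hamiltonian with $V_N$, and put
\[
u:=e^{-it\mathscr H_N/\hbar}\varphi(0)^{\otimes N},\qquad u':=e^{-it\mathscr H'_N/\hbar}\varphi(0)^{\otimes N}.
\]
By (\ref{Hardy}), both Hamiltonians are bounded below by $\frac14\sum_j|\Pi_j|^2-CN\hbar^{-2}$. Both initial energies are $O(N)$. Conservation of energy and symmetry give $\|\Pi_ju\|_2+\|\Pi_ju'\|_2\le C/\hbar$ for each particle $j$. Using (\ref{Hardy}) once more,
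\[
\frac d{dt}\|u-u'\|_2^2\le\frac2\hbar\big|\la u,(\mathscr H_N-\mathscr H_N')u'\ra\big|\le CN^{-9}\hbar^{-5}\le CN^{-6}.
\]
Since $R_N=uu^*$ and $R_N'=u'u'^*$, we conclude from $\|R_N-R_N'\|_1\le2\|u-u'\|_2$.
\end{proof}

\end{document}
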